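\documentclass[11pt]{amsart}
\usepackage{mathrsfs,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[The mass aspect of Poincar\'e--Einstein manifolds]{A sharp upper bound for the mass aspect of Poincar\'e--Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The product of a circle with an Einstein manifold can bound many Poincar\'e--Einstein manifolds, and these need not inherit its symmetries.

We show that the mass aspect of every such filling is at most the mass of the large anti-de Sitter black hole, whenever this black hole exists and has positive mass. Equality at a single point forces the filling to be that black hole. Chru\'sciel and Simon proved an inequality of this kind for static metrics and nonpositive mass. Our result needs no symmetry and no assumption on the topology.
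\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be the interior of a compact connected manifold of dimension $n+1 \geq 4$ with boundary $X$. A metric $g$ on $M$ is conformally compact if $x^2 g$ extends to a smooth metric up to $X$, where $x$ is a defining function for $X$. It is Poincar\'e--Einstein if, in addition, $\Ric = -ng$. The conformal class induced on $X$ determines the expansion of $x^2g$ below order $n$. The term of order $n$, known in physics as the stress tensor, depends on the global geometry of $M$. We are interested in how large this term can be when the conformal infinity is given.

The basic examples are the black holes of Hawking and Page \cite{Hawking-Page} and their generalizations (see \cite{Anderson}). Let $F$ be a closed manifold of dimension $n-1$ with $\Ric_F = (n-2)k \, g_F$, and let $\beta>0$. Throughout the paper we assume that
\begin{equation}
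\label{range}
-1 < \frac{k\beta^2}{4\pi^2} \leq \frac{1}{n(n-2)}.
\end{equation}
Put
\begin{equation}
\label{mass}
r_k = \frac{1}{n} \bigg ( \frac{2\pi}{\beta} + \sqrt{\frac{4\pi^2}{\beta^2} - n(n-2)k} \, \bigg ), \qquad \mu_k = \frac{1}{2} \, r_k^{n-2} \, (r_k^2+k).
\end{equation}
The \emph{large black hole} is the Poincar\'e--Einstein metric
\begin{equation}
\label{black.hole}
U^{-1} \, dr^2 + U \, dt^2 + r^2 \, g_F, \qquad U = r^2+k-2\mu_k \, r^{2-n},
\end{equation}
on $\mathbb{R}^2 \times F$, where $r \geq r_k$ and $t \in S^1_\beta := \mathbb{R}/\beta\mathbb{Z}$. Its conformal infinity is $S^1_\beta \times F$. The upper bound in \eqref{range} says that this metric exists, and the lower bound says that its mass $\mu_k$ is positive.

We allow slightly more general boundaries. A closed manifold $(X^n,\gamma)$ is \emph{of type $(\beta,k)$} if it is equipped with a map $t: X \to S^1_\beta$ such that $dt$ is parallel, $|dt|=1$, and $\Ric_\gamma = (n-2)k \, (\gamma - dt^2)$. This class contains the products $S^1_\beta \times F$ and the mapping tori of isometries of $F$. Every flat torus is of type $(\beta,0)$ for suitable $\beta$. By Theorem \ref{expansion.theorem}, a Poincar\'e--Einstein metric with such a conformal infinity can be written near $X$ as $g = x^{-2} \, (dx^2+g_x)$, where
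\begin{equation}
\label{expansion}
g_x = \Big ( 1+\frac{kx^2}{4} \Big )^2 dt^2 + \Big ( 1-\frac{kx^2}{4} \Big )^2 (\gamma-dt^2) + x^n \, h + O(x^{n+1})
\end{equation}
and $h$ is a trace-free tensor on $X$. We call the function
\[m = -\frac{n}{2(n-1)} \, h(\nabla t,\nabla t)\]
the \emph{mass aspect}. On the large black hole, $m \equiv \mu_k$. Our main result says that no other filling reaches this value anywhere.

\begin{theorem}
\label{main}
Let $(M,g)$ be a Poincar\'e--Einstein manifold of dimension $n+1 \geq 4$ whose conformal infinity $(X,\gamma)$ is of type $(\beta,k)$, where $\beta$ and $k$ satisfy \eqref{range}. Then $m \leq \mu_k$ at each point of $X$. If equality holds at one point, then $(X,\gamma)$ is a product $S^1_\beta \times F$ and $(M,g)$ is isometric to the large black hole \eqref{black.hole}.
\end{theorem}

For the round cylinder, this singles out one of the Hawking--Page metrics:

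\begin{corollary}
Let $\beta \leq 2\pi/\sqrt{n(n-2)}$. Among all Poincar\'e--Einstein fillings of $S^1_\beta \times S^{n-1}$, the large AdS--Schwarzschild metric is the unique maximizer of the total mass $\int_X m$.
\end{corollary}

On a flat torus there are many choices of $t$, and we obtain a bound for the whole tensor $h$:

\begin{corollary}
\label{torus}
Let $(M,g)$ be a Poincar\'e--Einstein filling of a flat torus $\mathbb{R}^n/\Gamma$, $n \geq 3$. For each nonzero vector $\alpha$ in the dual lattice $\Gamma^*$,
\[\frac{h(\alpha,\alpha)}{|\alpha|^2} \geq -\frac{n-1}{n} \, \Big ( \frac{4\pi |\alpha|}{n} \Big )^n.\]
Equality at a point implies that $g$ is the AdS soliton, that is, the metric \eqref{black.hole} with $k=0$ and $\beta = |\alpha|^{-1}$. Moreover, $|h| \leq C(n) \, \ell^{-n}$, where $\ell$ is the length of a shortest nonzero vector in $\Gamma$.
\end{corollary}

The first two assertions are Theorem \ref{main} with $\nabla t = \alpha/|\alpha|$. For the third, let $-\Lambda$ be the least eigenvalue of $h$ at some point, with unit eigenvector $e$. As $h$ is trace-free, its operator norm is at most $(n-1)\Lambda$. By \cite{Banaszczyk}, every point of $\mathbb{R}^n$ is within distance $\varrho = n/(2\ell)$ of $\Gamma^*$. Choose $\alpha \in \Gamma^*$ within distance $\varrho$ of $8n\varrho \, e$. Then $h(\alpha,\alpha) \leq -\frac{1}{2} \Lambda |\alpha|^2$, and the first assertion gives $\Lambda \leq C(n) \, \ell^{-n}$.

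The closest earlier result is due to Chru\'sciel and Simon \cite{Chrusciel-Simon}. They bound the mass of a three-dimensional static vacuum with negative cosmological constant by the mass of the model black hole with the same surface gravity. This inequality enters the uniqueness theorem of Lee and Neves \cite{Lee-Neves}. The maximum principle in \cite{Chrusciel-Simon} is applied to the gradient of the static potential, and it has the right sign only if the model has nonpositive mass. Other inequalities for static metrics can be found in \cite{Fischetti-Hickling-Wiseman} and \cite{Harvie-Wang}. Theorem \ref{main} covers the range of positive mass, in all dimensions, and no static potential is assumed to exist.

Without symmetry, Chang, Yang, and Zhang \cite{Chang-Yang-Zhang} proved rigidity theorems for the hyperbolic filling of $S^1 \times S^{n-1}$. In general, one cannot reduce to the explicit examples by extending the isometries of $X$. Delay \cite{Delay} has constructed fillings of certain products $S^1_\beta \times F$ which have less symmetry than their boundary.

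We next describe the proof. The black hole is a warped product over a surface $B$, and the projection $u$ to $B$ has tension field $\tau(u) = (n-1) \, \nabla \log r$. On an arbitrary filling, we replace the dimension of the fiber by $n+1-|du|^2$ and study the system
\begin{equation}
\label{pde}
\tau(u) = (n+1-|du|^2) \, (\nabla \log r) \circ u.
\end{equation}
Section \ref{models} introduces a family of target surfaces. In Section \ref{interior}, we show that the condition that $u$ be $1$-Lipschitz obeys a strong maximum principle, with equality only for warped products. Section \ref{boundary} contains a matching estimate at the boundary. In Section \ref{existence}, we solve \eqref{pde} on large compact domains by degree theory. If $M$ is not the large black hole, this can be done even after lowering the mass of the target slightly. In Section \ref{conclusion}, we compare lengths of curves near infinity and deduce that $m$ is at most the lowered mass.

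Three ideas are borrowed. The maximum principle for the largest singular value of a map is modeled on the comparison principle of Bamler and Brendle \cite{Bamler-Brendle} for Ricci flows; see also \cite{Flower-Lee-Schulze}. We vary the eigenvector to first order, as in Andrews' maximum principle for tensors \cite{Andrews}. The use of curves near infinity to bound the stress tensor has a Lorentzian counterpart in work of Kelly and Wall \cite{Kelly-Wall}.

\begin{remark}
The proof of Theorem \ref{main} uses only the expansion \eqref{expansion} and the inequality $\Ric \geq -ng$. The theorem does not classify the fillings with $m<\mu_k$.
\end{remark}

\section{The model surfaces}

\label{models}

Let $r_0>0$, and let $U$ be a smooth function on $[r_0,\infty)$ with $U(r_0)=0$, $U'(r_0) = 4\pi/\beta$, and $U>0$ on $(r_0,\infty)$. Consider the metric
\[g_B = U^{-1} \, dr^2 + U \, dt^2, \qquad t \in S^1_\beta.\]
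In the coordinate $z = \sqrt{r-r_0} \, e^{2\pi i t/\beta}$, this is a smooth metric on $B = \mathbb{R}^2$, and $r = r_0+|z|^2$ is a smooth function. We call the point $z=0$ the tip. The Hessian of $r$ and the Gauss curvature are
\[D^2 r = \frac{1}{2} \, U' \, g_B, \qquad K = -\frac{1}{2} \, U''.\]
We write $Y = \nabla \log r$. A point of $B$ is called \emph{standard} if, near that point, $U = r^2+l-2\mu \, r^{2-n}$ for some constants $l \in \mathbb{R}$ and $\mu>0$. At a standard point,
\begin{equation}
\label{standard}
D^2 \log r = (1+a) \, g_B - Y \otimes Y, \qquad K = -1+(n-1)a,
\end{equation}
where $a = (n-2)\mu \, r^{-n} > 0$.

Fix a number $k_0$ with $-4\pi^2/\beta^2 < k_0 < \min \{k,0\}$. For $l \in [k_0,k]$, define $r_l$ and $\mu_l$ by \eqref{mass}, with $l$ in place of $k$. These numbers depend continuously on $l$, and
\[nr_l + (n-2) \, \frac{l}{r_l} = \frac{4\pi}{\beta}.\]
We have $\mu_l>0$. This is clear if $l \geq 0$. If $l<0$, the function $nr+(n-2)l/r$ is increasing and takes the value $2\sqrt{-l} < 4\pi/\beta$ at $r = \sqrt{-l}$, so that $r_l^2+l>0$.

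Fix $R > \max_l r_l$ and a smooth function $\zeta \geq 0$ with $\zeta = 0$ for $r \leq R$ and $\zeta = 1$ for $r \geq R+1$. For $l \in [k_0,k]$ and $0 \leq \varepsilon \leq \bar{\varepsilon} := \frac{1}{2} \min_l \mu_l$, let
\[U_{l,\varepsilon}(r) = r^2+l-2 \, (\mu_l - \varepsilon \, \zeta(r)) \, r^{2-n}, \qquad r \geq r_l.\]
These functions satisfy the conditions above, and we denote the resulting surfaces by $B_{l,\varepsilon}$. The surface $B_{k,0}$ is the base of the large black hole. All points of $B_{l,0}$ are standard. On $B_{l,\varepsilon}$, all points outside the annulus
\[\mathcal{A} = \{R \leq r \leq R+1\}\]
are standard. In the coordinate $z$, the metric and the function $r$ depend continuously on $(l,\varepsilon)$ in $C_{\text{\rm loc}}^\infty$. The distance $d(r) = \int_{r_l}^r U_{l,\varepsilon}^{-1/2}$ from the tip satisfies
\begin{equation}
\label{distance}
|d(r) - \log r| \leq C,
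\end{equation}
where $C$ does not depend on $l$ and $\varepsilon$.

\section{A maximum principle for the Lipschitz constant}

\label{interior}

In this section, $(M,g)$ is any manifold of dimension $n+1$ with $\Ric \geq -ng$, $B$ is a surface as in Section \ref{models}, and $u: M \to B$ is a smooth solution of \eqref{pde}. Let $\lambda_1 \geq \lambda_2 \geq 0$ be the eigenvalues of $P = du \, du^*$. We put
\[\nu = n+1-\lambda_1-\lambda_2, \qquad S = g - u^* g_B.\]
Thus $\tau(u) = \nu Y$.

Given a point $p \in M$, choose an orthonormal basis $e_1,e_2$ of $T_{u(p)} B$ with $Pe_i = \lambda_i e_i$. We extend it to a frame of $u^* TB$ by parallel transport along geodesics from $p$, so that $De_i = 0$ and $\Delta e_i = 0$ at $p$. Define
\[v_i = du^*(e_i), \qquad Q_i = \langle Ddu,e_i \rangle, \qquad b = \langle Y,e_1 \rangle.\]
The $Q_i$ are symmetric $2$-tensors, and $P_{ij} = \langle v_i,v_j \rangle$. At $p$, we have
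\begin{equation}
\label{first.order}
\tr Q_1 = \nu b, \qquad \nabla P_{ij} = Q_i v_j + Q_j v_i.
\end{equation}

\begin{proposition}
\label{bochner}
Suppose that $u(p)$ is a standard point and $\lambda_1(p) \leq 1$. Let $\varphi$ be a smooth function near $p$ with $\varphi \geq \lambda_1$ and $\varphi(p) = \lambda_1(p)$. Then, at $p$,
\[\frac{1}{2} \, \Delta \varphi + 2b \, \langle \nabla \varphi,v_1 \rangle \geq |Q_1 - bS|^2 + na \, \lambda_1 \, (1-\lambda_2).\]
\end{proposition}

\textbf{Proof.}
Choose a function $\eta$ with $\eta(p)=0$ and $\nabla \eta(p) = b \, v_2$. Evaluating $\varphi \, g_B - P$ on $e_1+\eta e_2$, we see that
\[\varphi \, (1+\eta^2) - P_{11} - 2\eta \, P_{12} - \eta^2 \, P_{22} \geq 0,\]
with equality at $p$. From now on, all quantities are evaluated at $p$. Writing $Z = \nabla P_{12}$, we obtain $\nabla \varphi = 2Q_1v_1$ and
\begin{equation}
\label{step.1}
\frac{1}{2} \, \Delta \varphi \geq \frac{1}{2} \, \Delta P_{11} + 2b \, \langle Z,v_2 \rangle - b^2 \lambda_2 (\lambda_1-\lambda_2).
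\end{equation}
The Bochner formula for maps \cite{Eells-Sampson} gives
\[\frac{1}{2} \, \Delta P_{11} = |Q_1|^2 + \langle D_{v_1} \tau(u),e_1 \rangle + \Ric(v_1,v_1) - K \lambda_1 \lambda_2.\]
Since $du(v_1) = \lambda_1 e_1$, it follows from \eqref{pde} and \eqref{standard} that
\begin{equation}
\label{step.2}
\frac{1}{2} \, \Delta P_{11} \geq |Q_1|^2 + b \, \langle \nabla \nu,v_1 \rangle + \lambda_1 \, \big [ \nu \, (1+a-b^2) - n - K\lambda_2 \big ].
\end{equation}
By \eqref{first.order},
\begin{equation}
\label{step.3}
\begin{aligned}
\langle \nabla \nu,v_1 \rangle &= -2Q_1(v_1,v_1) - 2Q_2(v_1,v_2) \\
&= -2Q_1(v_1,v_1) + 2Q_1(v_2,v_2) - 2 \, \langle Z,v_2 \rangle.
\end{aligned}
\end{equation}
We now complete a square. Since $S = g - v_1 \otimes v_1 - v_2 \otimes v_2$, we have
\[\langle Q_1,S \rangle = \nu b - Q_1(v_1,v_1) - Q_1(v_2,v_2), \qquad |S|^2 = \nu - \sum_{i=1}^2 \lambda_i(1-\lambda_i).\]
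Therefore,
\begin{equation}
\label{step.4}
\begin{aligned}
|Q_1|^2 &= |Q_1-bS|^2 - 2b \, Q_1(v_1,v_1) - 2b \, Q_1(v_2,v_2) \\
&\quad + b^2 \, \Big ( \nu + \sum_{i=1}^2 \lambda_i(1-\lambda_i) \Big ).
\end{aligned}
\end{equation}
When \eqref{step.1}--\eqref{step.4} are combined, the terms $Q_1(v_2,v_2)$ and $\langle Z,v_2 \rangle$ cancel. What remains is
\begin{align*}
\frac{1}{2} \, \Delta \varphi + 4b \, Q_1(v_1,v_1) &\geq |Q_1-bS|^2 + (n+1) \, b^2 \, (1-\lambda_1) \\
&\quad + \lambda_1 \, \big [ \nu \, (1+a) - n - K\lambda_2 \big ].
\end{align*}
Finally, the formula for $K$ in \eqref{standard} yields
\[\nu \, (1+a) - n - K\lambda_2 = (1+a)(1-\lambda_1) + na \, (1-\lambda_2).\]
As $\lambda_1 \leq 1$, the proposition follows. \qed

\begin{corollary}
\label{open}
Suppose that $\lambda_1 \leq 1$ on $M$. If $p$ is an interior point with $\lambda_1(p)=1$ and $u(p)$ is standard, then $\lambda_1 = 1$ in a neighborhood of $p$.
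\end{corollary}

\textbf{Proof.}
Combine Proposition \ref{bochner} with Lemma \ref{hopf}. \qed

\begin{proposition}
\label{rigidity}
Suppose that $M$ is complete and connected and that $B = B_{k,0}$. If $\lambda_1 \leq 1$, with equality somewhere, then $(M,g)$ is isometric to a warped product $(B \times F,g_B + r^2 g_F)$, and $u$ corresponds to the projection to $B$.
\end{proposition}

\textbf{Proof.}
By Corollary \ref{open}, $\lambda_1 \equiv 1$. Proposition \ref{bochner} with $\varphi \equiv 1$ gives $\lambda_2 \equiv 1$ and $Q_1 = bS$. So $u$ is a Riemannian submersion. Moreover, $e_1$ may be any unit vector, and hence $Ddu = S \otimes Y$.

Let $W$ be a vector field on $B$, and let $\hat{W} = du^*(W)$ be its horizontal lift. Then
\[\langle D_V \hat{W},V' \rangle = \langle Y,W \rangle \, S(V,V') + \langle D_{du(V)} W,du(V') \rangle\]
for all $V,V'$. The right hand side vanishes if $V$ is horizontal and $V'$ is vertical, so the horizontal distribution is integrable. Symmetrizing gives $\mathscr{L}_{\hat{W}} S = 2 \, \langle Y,W \rangle \, S$, that is, $\mathscr{L}_{\hat{W}}(r^{-2} S) = 0$.

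Let $F$ be the fiber over the tip. Since $M$ is complete, every path in $B$ can be lifted horizontally. Since $B$ is simply connected, lifting paths from the tip defines a diffeomorphism $B \times F \to M$. Under this map, $r^{-2} S$ becomes a fixed metric $g_F$ on $F$. \qed

\section{The boundary estimate}

\label{boundary}

Let $\Omega$ be a compact manifold of dimension $n+1$ with boundary $\Sigma$. We denote the outward unit normal by $N$, the second fundamental form by $A = DN$, and the mean curvature by $H = \tr A$. Given a smooth map $t: \Sigma \to S^1_\beta$ and a number $\rho \geq r_0$ with $U'(\rho) \geq 0$, we impose the boundary condition
\begin{equation}
\label{dirichlet}
u(y) = (\rho,t(y)) \qquad \text{for $y \in \Sigma$}.
\end{equation}
For $\rho=r_0$, this means that $\Sigma$ is mapped to the tip. Put
\[\chi = \frac{\sqrt{U(\rho)}}{\rho}, \qquad \sigma = U(\rho) \, |dt|^2, \qquad \omega = \frac{1}{2} \, U'(\rho) \sqrt{U(\rho)} \, |dt|^2.\]
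Here and below, the norm $|dt|$ and the Hessian $D_\Sigma^2 t$ refer to the induced metric $g_\Sigma$.

\begin{proposition}
\label{boundary.estimate}
Suppose that, at each point of $\Sigma$,
\begin{equation}
\label{conditions}
\begin{gathered}
\sigma<1, \qquad A \geq \omega \, g_\Sigma, \\
H > (n-\sigma) \chi + \omega + n \, (1-\sigma)^{-\frac{3}{2}} \sqrt{U(\rho)} \, |D_\Sigma^2 t|.
\end{gathered}
\end{equation}
If $u: \Omega \to B$ is a smooth solution of \eqref{pde} and \eqref{dirichlet} with $\lambda_1 \leq 1$, then $\lambda_1<1$ on $\Sigma$.
\end{proposition}

\textbf{Proof.}
Assume that $\lambda_1(p)=1$ for some $p \in \Sigma$. We use the notation of Section \ref{interior} at $p$. Write $v_1 = cN+w$ with $w$ tangent to $\Sigma$. By \eqref{dirichlet}, $|w|^2 \leq \sigma$. Since $|v_1|=1$, we may choose the sign of $e_1$ so that $c \geq \sqrt{1-\sigma}$.

The function $P_{11}$ has a maximum at $p$, so $Q_1v_1$ is a nonnegative multiple of $N$. Hence
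\[c^2 \, Q_1(N,N) - Q_1(w,w) = Q_1(v_1,cN-w) \geq 0,\]
and it follows that
\begin{equation}
\label{trace}
\nu b = \tr Q_1 \geq \tr_\Sigma Q_1 + c^{-2} \, Q_1(w,w).
\end{equation}
If $\rho=r_0$, then $b=0$, $w=0$, and $Q_1 = A$ on $T\Sigma$. In this case \eqref{trace} gives $H \leq 0$, contrary to \eqref{conditions}.

Now let $\rho>r_0$. Let $q \in [-1,1]$ be the component of $du(N)$ in the direction $\nabla r/|\nabla r|$. The image of $T\Sigma$ under $du$ is orthogonal to $\nabla r$. Therefore,
\[b = \langle Y,du(v_1) \rangle = cq\chi, \qquad \lambda_2 = \det P = \sigma q^2.\]
As $n \geq 3$, the function $q \mapsto (n-\sigma q^2) \, q$ is increasing on $[-1,1]$. Thus
\begin{equation}
\label{left}
c^{-1} \, \nu b = (n-\sigma q^2) \, q\chi \leq (n-\sigma) \chi.
\end{equation}
On $B$ we have $D_{\partial_t} \partial_t = -\frac{1}{2} \, U' \, \nabla r$. Differentiating \eqref{dirichlet} twice, we find that
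\[Q_1|_{T\Sigma} = c \, \Big ( A - \frac{q}{2} \, U'(\rho) \sqrt{U(\rho)} \, dt^2 \Big ) + \langle \partial_t,e_1 \rangle \, D_\Sigma^2 t.\]
The tensor in parentheses is nonnegative, because $A \geq \omega \, g_\Sigma$, and its trace is at least $H-\omega$. Consequently,
\[c^{-1} \, \big ( \tr_\Sigma Q_1 + c^{-2} \, Q_1(w,w) \big ) \geq H - \omega - (\sqrt{n}+1) \, c^{-3} \sqrt{U(\rho)} \, |D_\Sigma^2 t|.\]
Since $\sqrt{n}+1 \leq n$, this inequality, \eqref{trace}, and \eqref{left} together contradict \eqref{conditions}. \qed

\medskip

For the rest of the paper, $(M,g)$ is as in Theorem \ref{main}. For small $\xi>0$, let $\Omega_\xi$ be the compact connected domain obtained by removing the collar $\{x<\xi\}$ from $M$. Its boundary $\Sigma_\xi$ is identified with $X$ and so carries the map $t$. By \eqref{expansion}, we have on $\Sigma_\xi$
\begin{equation}
\label{level.sets}
\begin{gathered}
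|A-g_\Sigma| = O(\xi^2), \qquad H = n + \frac{(n-2)k}{2} \, \xi^2 + O(\xi^3), \\
|dt|^2 = \xi^2+O(\xi^4), \qquad |D_\Sigma^2 t| = O(\xi^{n+2}).
\end{gathered}
\end{equation}

Suppose that $l \in (k_0,k)$, $\varepsilon \in [0,\bar{\varepsilon}]$, and $\theta \in [\frac{1}{2},1)$ satisfy
\begin{equation}
\label{theta}
l \, (n\theta^{-2}-2) < (n-2)k.
\end{equation}
For given $l$, this holds whenever $\theta$ is close enough to $1$. We deform the target and the radius $\rho$ along a path consisting of three pieces:
\begin{itemize}
\item[(i)] The target is $B_{k_0,0}$, and $\rho$ increases from $r_{k_0}$ to $\theta/\xi$.
\item[(ii)] The target is $B_{l',0}$, where $l'$ increases from $k_0$ to $l$, and $\rho = \theta/\xi$.
\item[(iii)] The target is $B_{l,\varepsilon'}$, where $\varepsilon'$ increases from $0$ to $\varepsilon$, and $\rho = \theta/\xi$.
\end{itemize}

\begin{lemma}
\label{path}
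If $\xi$ is small enough, depending on $l$ and $\theta$, then \eqref{conditions} holds on $\Sigma_\xi$ along the entire path.
\end{lemma}

\textbf{Proof.}
For small $\xi$, we have $U'(\rho)>0$ along the path. Both $U(\rho)$ and $\frac{1}{2} U'(\rho) \sqrt{U(\rho)}$ are at most $\rho^2+C$. So $\sigma$ and $\omega$ are at most $\theta^2+O(\xi^2)$. This gives the first two conditions. It also shows that the last term in the third condition is $O(\xi^{n+1})$. By \eqref{level.sets}, it remains to find a constant $\hat{k}<k$ such that
\begin{equation}
\label{goal}
\Phi := (n-\sigma)\chi + \omega \leq n + \frac{(n-2)\hat{k}}{2} \, \xi^2
\end{equation}
for small $\xi$. On $B_{l',\varepsilon'}$, we have
\[\chi = 1+\frac{l'}{2\rho^2} + O(\rho^{-3}), \qquad \omega = \sigma \, \Big ( 1-\frac{l'}{2\rho^2} + O(\rho^{-3}) \Big )\]
as $\rho \to \infty$, uniformly in the parameters. Hence
\begin{equation}
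\label{Phi}
\Phi = n + \frac{(n-2\sigma) \, l'}{2\rho^2} + O(\rho^{-3}).
\end{equation}
On (ii) and (iii), we have $\sigma = \theta^2+O(\xi^2)$ and $l' \leq l$. Thus
\[\Phi \leq n+\frac{l}{2} \, (n\theta^{-2}-2) \, \xi^2+O(\xi^3),\]
and \eqref{goal} follows from \eqref{theta}.

On (i), choose $\hat{k}$ with $k_0<\hat{k}<\min\{k,0\}$. By \eqref{Phi}, there is a constant $\rho_1$, independent of $\xi$, such that $\Phi \leq n+\frac{1}{2} (n-2) \hat{k} \, \rho^{-2}$ for $\rho \geq \rho_1$. This implies \eqref{goal} for such $\rho$, because $\hat{k}<0$ and $\rho \leq 1/\xi$. For $\rho \leq \rho_1$, we have $\omega = O(\xi^2)$ and $\chi^2 \leq 1+k_0 \, \rho_1^{-2} < 1$, so \eqref{goal} holds for small $\xi$. \qed

\section{Existence of $1$-Lipschitz solutions}

\label{existence}

We say that $(M,g)$ is \emph{extremal} if the conclusion in the equality case of Theorem \ref{main} holds. Corollary \ref{open} gives no information over the annulus $\mathcal{A}$ when $\varepsilon>0$. The next result deals with these points.

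\begin{proposition}
\label{annulus}
Suppose that $(M,g)$ is not extremal. Then there is a number $0<\varepsilon_0 < \min\{\bar{\varepsilon},k-k_0\}$ with the following property. Let $l \in [k-\varepsilon_0,k]$, $\varepsilon \in [0,\varepsilon_0]$, $\xi \in (0,\varepsilon_0]$, and $\theta \in [\frac{1}{2},1]$. Let $u: \Omega_\xi \to B_{l,\varepsilon}$ be a smooth solution of \eqref{pde} and \eqref{dirichlet} with $\rho = \theta/\xi$ and $\lambda_1 \leq 1$. Then $\lambda_1<1$ on $u^{-1}(\mathcal{A})$.
\end{proposition}

\textbf{Proof.}
We begin with two estimates which hold for all such maps $u$, with uniform constants. A point $(x,y)$ of the collar with $x \geq \xi$ is joined to $(\xi,y)$ by a segment of length $\log(x/\xi)$. Since $u$ is $1$-Lipschitz, \eqref{distance} implies
\begin{equation}
\label{proper}
r(u(x,y)) \geq \frac{1}{Cx}.
\end{equation}
For small $x$, it follows that $|dt|_{g_B} = U^{-1/2} \leq Cx$ at $u(x,y)$. Integrating along the segment, we obtain
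\begin{equation}
\label{angle}
\text{\rm dist}_{S^1_\beta} \big ( t(u(x,y)),t(y) \big ) \leq Cx.
\end{equation}

If the proposition fails, there are solutions $u_j$ with $l_j \to k$, $\varepsilon_j \to 0$, and $\xi_j \to 0$, and points $p_j \in u_j^{-1}(\mathcal{A})$ at which $\lambda_1=1$. By \eqref{proper}, the points $p_j$ stay in a compact subset of $M$. Hence the maps $u_j$ are locally uniformly bounded in $C^1$. Elliptic estimates for \eqref{pde} then give local bounds for all derivatives. A subsequence converges smoothly to a solution $u: M \to B_{k,0}$ which satisfies \eqref{proper} and \eqref{angle}. Moreover, $\lambda_1 \leq 1$, with equality at some point.

By Proposition \ref{rigidity}, $(M,g)$ is a warped product over $B_{k,0}$ with projection $u$. The fiber $F$ is compact by \eqref{proper}. The function $1/r$ therefore defines a second smooth conformal compactification of $(M,g)$, with boundary $(S^1_\beta \times F,dt^2+g_F)$. By Theorem \ref{compactification}, the identity map of $M$ induces a conformal diffeomorphism $X \to S^1_\beta \times F$. It preserves $t$ by \eqref{angle}. Since $|dt|=1$ on both sides, it is an isometry. In particular, $\Ric_F = (n-2)k \, g_F$, and $(M,g)$ is extremal. This is a contradiction. \qed

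\begin{proposition}
\label{solutions}
Suppose that $(M,g)$ is not extremal, and let $\varepsilon_0$ be as in Proposition \ref{annulus}. Let $l \in [k-\varepsilon_0,k)$ and $\theta \in [\frac{1}{2},1)$ satisfy \eqref{theta}. For all sufficiently small $\xi$, there is a smooth map $u: \Omega_\xi \to B_{l,\varepsilon_0}$ with $\lambda_1<1$ which satisfies \eqref{dirichlet} with $\rho = \theta/\xi$.
\end{proposition}

\textbf{Proof.}
Take $\xi \leq \varepsilon_0$ so small that Lemma \ref{path} applies with $\varepsilon = \varepsilon_0$. We parametrize the path (i)--(iii) by $s \in [0,1]$. In the coordinate $z$, equation \eqref{pde} takes the form $\Delta u = f_s(u,du)$. For $v \in E := C^1(\Omega_\xi,\mathbb{R}^2)$, let $T_s(v)$ be the solution $u$ of the linear equation $\Delta u = f_s(v,dv)$ with the boundary values \eqref{dirichlet}. By $W^{2,p}$ estimates, the map $(s,v) \mapsto T_s(v)$ is continuous and compact. Its fixed points are smooth up to the boundary.

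By \eqref{distance}, there is a number $L$ such that $\sup |v| < L$ for all $s$ and all maps $v \in E$ satisfying \eqref{dirichlet} and $\lambda_1 \leq 1$. Let
\[\mathcal{O} = \{(s,v) \in [0,1] \times E: \, \sup |v| < L, \ \sup \lambda_1(v) < 1\},\]
where $\lambda_1(v)$ is computed with the target metric belonging to $s$. This set is bounded and relatively open.

\textit{Step 1: There is no fixed point on the relative boundary of $\mathcal{O}$.} Let $u = T_s(u)$ satisfy $\lambda_1 \leq 1$. We must show that the closed set $\{\lambda_1=1\}$ is empty. It does not meet $\Sigma_\xi$, by Proposition \ref{boundary.estimate} and Lemma \ref{path}. Its image consists of standard points; this is automatic on (i) and (ii), and follows from Proposition \ref{annulus} on (iii). By Corollary \ref{open}, the set is open. As $\Omega_\xi$ is connected, it is empty.

\textit{Step 2: The degree at $s=0$ equals $1$.} For $s=0$, the boundary is mapped to the tip of $B_{k_0,0}$. A solution with $\lambda_1 \leq 1$ satisfies
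\[\Delta (r \circ u) = \frac{1}{2} \, U' \, |du|^2 + \nu \, \frac{U}{r} \geq 0,\]
and so $u \equiv 0$. Conversely, the zero map is a solution. The derivative of $T_0$ at $0$ is $c \, \Delta^{-1}$, where $\Delta^{-1}$ is the inverse of the Dirichlet Laplacian and $c = 2\pi(n+1)/(\beta r_{k_0}) > 0$. The operators $I - \vartheta c \, \Delta^{-1}$ are invertible for $0 \leq \vartheta \leq 1$. So the fixed point $0$ has index $1$.

By Theorem \ref{degree}, $T_1$ has a fixed point $u$ with $(1,u) \in \mathcal{O}$. \qed

\section{Proof of Theorem \ref{main}}

\label{conclusion}

If $(M,g)$ is extremal, then $m \equiv \mu_k$. So it suffices to rule out the possibility that $(M,g)$ is not extremal and $m(y_0) \geq \mu_k$ at some point $y_0 \in X$. Assume that this happens. After adding a constant to $t$, we may suppose that $t(y_0)=0$.

\textit{Step 1: A surface in $M$.} Let $\varepsilon_0$ be as in Proposition \ref{annulus}, and let $U_* = U_{k,\varepsilon_0}$. For large $r$, we have $U_* = r^2+k-2\mu_* r^{2-n}$ with $\mu_* = \mu_k-\varepsilon_0$. Define $x = x_*(r)$ by the conditions $dx/x = -U_*^{-1/2} \, dr$ and $r \, x_*(r) \to 1$ as $r \to \infty$. Integration gives
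\[r = \frac{1}{x} - \frac{kx}{4} + \frac{\mu_*}{n} \, x^{n-1} + O(x^n),\]
and therefore
\begin{equation}
\label{model.expansion}
x^2 \, U_* = \Big ( 1+\frac{kx^2}{4} \Big )^2 - \frac{2(n-1)}{n} \, \mu_* \, x^n + O(x^{n+1}).
\end{equation}
Let $t \mapsto y(t)$ be the integral curve of $\nabla t$ in $(X,\gamma)$ with $y(0)=y_0$. Define $\iota(r,t) = (x_*(r),y(t)) \in M$. Then
\[\iota^* g = U_*^{-1} \, dr^2 + \tilde{U}(r,t) \, dt^2.\]
Comparing \eqref{expansion} with \eqref{model.expansion}, we find
\[\tilde{U} = U_* - \frac{2(n-1)}{n} \, (m(y(t))-\mu_*) \, r^{2-n} + O(r^{1-n}).\]
Recall that $m(y_0)-\mu_* \geq \varepsilon_0$. Hence there are constants $R_1$ and $\delta_1>0$ such that
\begin{equation}
\label{shorter}
\tilde{U} \leq U_* - \varepsilon_0 \, r^{2-n} \qquad \text{for $r \geq R_1$ and $|t| \leq \delta_1$}.
\end{equation}
We enlarge $R_1$ so that all functions $U = U_{l,\varepsilon}$ satisfy $\frac{1}{2} r^2 \leq U \leq 2r^2$ and $U' \geq r$ for $r \geq R_1$.

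\textit{Step 2: The maps.} Choose $l_j \nearrow k$, and then $\theta_j \nearrow 1$ such that \eqref{theta} holds. Next choose $\xi_j \to 0$ so small that Proposition \ref{solutions} applies and that $\rho_j = \theta_j/\xi_j$ satisfies $x_*(\rho_j) \geq \xi_j$. Note that $x_*(\rho_j)/\xi_j \to 1$. We obtain maps
\[u_j: \Omega_{\xi_j} \to B_j := B_{l_j,\varepsilon_0}\]
which do not increase the length of curves and satisfy $u_j(\xi_j,y) = (\rho_j,t(y))$. Writing $U_j = U_{l_j,\varepsilon_0}$, we have
\[\eta_j := \sup_{r \geq R_1} |U_j-U_*| \to 0.\]

\textit{Step 3: Geodesics in $B_j$.} Fix a small number $\delta \in (0,\delta_1)$. For large $j$, let $\Gamma_j$ be a minimizing unit-speed geodesic in $B_j$ from $(\rho_j,-\delta)$ to $(\rho_j,\delta)$. Let $L_j$ be its length, and let $\bar{r}_j$ be the minimum of $r$ on $\Gamma_j$. We compare $\Gamma_j$ with the path made of two radial segments and an arc of the circle $\{r=1/\delta\}$. This gives
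\[2 \, (d(\rho_j)-d(\bar{r}_j)) \leq L_j \leq 2 \, (d(\rho_j)-d(1/\delta)) + 2\sqrt{2}.\]
By \eqref{distance}, $\bar{r}_j \geq 1/(C\delta)$, with $C$ independent of $j$ and $\delta$. For small $\delta$, the geodesic therefore stays in the region $\{r > R_1\}$.

Along $\Gamma_j$, the quantity $J = U_j \, \dot{t}$ is constant, and
\[\dot{r}^2 = U_j - J^2, \qquad \ddot{r} = \frac{1}{2} \, U_j' \geq \frac{r}{2}.\]
In particular, $r$ is strictly convex along $\Gamma_j$. So $r \leq \rho_j$, and the minimum of $r$ is attained at an interior point, which we take as the origin of the arclength parameter $s$. Then $J^2 = U_j(\bar{r}_j)$ and $r \geq \bar{r}_j \cosh(s/\sqrt{2})$. Thus
\begin{equation}
\label{integral}
\int_{\Gamma_j} r^{-2} \, ds \leq 3 \, \bar{r}_j^{-2}.
\end{equation}
It follows that $t$ is monotone along $\Gamma_j$, with total variation at most $9/\bar{r}_j \leq C\delta$. The change in $t$ is congruent to $2\delta$ modulo $\beta$. If $\delta$ is small, it must equal $2\delta$. Consequently, $|t| \leq \delta$ along $\Gamma_j$, and $\bar{r}_j \leq 5/\delta$.

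From now on $\delta$ is fixed. Since $\rho_j \to \infty$, the parameter interval of $\Gamma_j$ contains $[0,1]$ for large $j$. On $[0,1]$, the function $r$ is bounded from above and $|\dot{t}|$ is bounded away from zero, uniformly in $j$. Hence
\begin{equation}
\label{gain}
\int_{\Gamma_j} r^{2-n} \, \dot{t}^2 \, ds \geq c_0
\end{equation}
for some constant $c_0>0$ which does not depend on $j$.

\textit{Step 4: Comparison of lengths.} The curve $\iota \circ \Gamma_j$ lies in $\Omega_{\xi_j}$. By \eqref{shorter}, its squared speed satisfies
\begin{align*}
U_*^{-1} \, \dot{r}^2 + \tilde{U} \, \dot{t}^2 &= 1 + (U_*^{-1}-U_j^{-1}) \, \dot{r}^2 + (\tilde{U}-U_j) \, \dot{t}^2 \\
&\leq 1 + 4\eta_j \, r^{-2} - \varepsilon_0 \, r^{2-n} \, \dot{t}^2.
\end{align*}
In view of \eqref{integral} and \eqref{gain}, its length is at most $L_j - \frac{1}{2} \, \varepsilon_0 c_0 + o(1)$. We extend the curve at both ends to $\Sigma_{\xi_j}$ by segments in the $x$-direction, each of length $\log(x_*(\rho_j)/\xi_j) = o(1)$. For large $j$, the result is a curve in $\Omega_{\xi_j}$ from $(\xi_j,y(-\delta))$ to $(\xi_j,y(\delta))$ of length less than $L_j$. Its image under $u_j$ joins the endpoints of $\Gamma_j$ and also has length less than $L_j$. This contradicts the minimizing property of $\Gamma_j$, and Theorem \ref{main} is proved. \qed

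\appendix

\section{Background results}

We record the standard facts used above. The first is the Fefferman--Graham expansion.

\begin{theorem}[see \cite{Graham}, Section 2]
\label{expansion.theorem}
Let $g$ be a Poincar\'e--Einstein metric, and let $\gamma$ represent its conformal infinity. In a suitable collar, $g = x^{-2}(dx^2+g_x)$, where $g_x$ is smooth up to $x=0$ and $g_0=\gamma$. If $x^{-2}(dx^2+\tilde{g}_x)$ is another metric of this form which is Einstein near $x=0$, then $g_x-\tilde{g}_x = x^n h+O(x^{n+1})$ with $\tr_\gamma h=0$.
\end{theorem}

To obtain \eqref{expansion}, take as the second metric
\[(r^2+k)^{-1} \, dr^2+(r^2+k) \, dt^2+r^2 \, (\gamma-dt^2), \qquad r = \frac{1}{x}-\frac{kx}{4}.\]
Formula \eqref{model.expansion}, with $\mu_k$ in place of $\mu_*$, shows that $m \equiv \mu_k$ on the large black hole.

\begin{theorem}[Chru\'sciel--Herzlich \cite{Chrusciel-Herzlich}, Section 6]
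\label{compactification}
Given two smooth conformal compactifications of the same Riemannian manifold, the identity map of the interior extends to a conformal diffeomorphism up to the boundary.
\end{theorem}

The next lemma is Hopf's maximum principle, formulated with test functions.

\begin{lemma}
\label{hopf}
Let $f \leq 1$ be a continuous function on a connected open set in a Riemannian manifold. Suppose that there is a constant $C$ such that $\Delta \varphi + C \, |\nabla \varphi| \geq 0$ at every point where a smooth function $\varphi$ touches $f$ from above. If $f=1$ somewhere, then $f \equiv 1$.
\end{lemma}

\textbf{Proof.}
Otherwise, there is a small closed ball, with center $q$ and radius $\delta$, which meets $\{f=1\}$ in exactly one point $p$, and $p$ lies on its boundary. For large $\Lambda$, the function $\psi = e^{-\Lambda \, \text{\rm dist}(q,\cdot)^2} - e^{-\Lambda\delta^2}$ satisfies $\Delta \psi > C \, |\nabla \psi|$ on a small closed ball $V$ around $p$. For small $\eta>0$, we have $f+\eta\psi<1$ on $\partial V$, while $f+\eta\psi=1$ at $p$. So $f+\eta\psi$ has an interior maximum in $V$. At that point, a function of the form $\text{\rm const} - \eta\psi$ touches $f$ from above, which is impossible. \qed

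\begin{theorem}[Leray--Schauder \cite{Leray-Schauder}]
\label{degree}
Let $E$ be a Banach space, and let $\mathcal{O} \subset [0,1] \times E$ be bounded and relatively open. Let $T: \bar{\mathcal{O}} \to E$ be continuous and compact, with $T_s(v) \neq v$ on the relative boundary of $\mathcal{O}$. Then the degree of $I-T_s$ on $\{v: (s,v) \in \mathcal{O}\}$ does not depend on $s$. If it is nonzero, then $T_s$ has a fixed point in this set for each $s$.
\end{theorem}

\end{document}
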